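\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheoremstyle{maintheorem}{}{}{\itshape}{}{\bfseries}{}{.5em}{#1 \thmnote{#3}.}
\theoremstyle{maintheorem}
\newtheorem*{mainthm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\M}{\operatorname{MCG}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSp}{\operatorname{PSp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Z}{\mathbb Z}
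\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\I}{\mathcal I}
\newcommand{\Sys}{\mathcal C}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{On the smallest non-symplectic quotients of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a compact orientable surface of genus $g\ge4$, we determine the least order of a finite quotient of the mapping class group that does not factor through $\Sp_{2g}(\Z)$. For $g\ge 8$ we show that every finite simple quotient other than the groups $\PSp_{2g}(p)$ has order at least doubly exponential in $g$. Both results rest on a theorem about representations: for $g\ge4$ and in any characteristic, every irreducible projective representation of dimension less than $2^g$ factors through $\Sp_{2g}(\Z)$. The bound $2^g$ is optimal when there are at least two boundary components.
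\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma_{g,b}$ be the compact connected oriented surface of genus $g$ with $b$ boundary components. Kielak and Pierro \cite{KP} settled a conjecture of Zimmermann \cite{Zim} by showing that for $g\ge3$ the mapping class group $\M(\Sigma_{g,b})$ has no non-trivial quotient smaller than $\Sp_{2g}(2)$. Kolay \cite{Kol} later found an elementary proof. Neither work identifies the quotients that come next.

Call a quotient \emph{symplectic} if the quotient map factors through the natural map $\M(\Sigma_{g,b})\to\Sp_{2g}(\Z)$. By the congruence subgroup property \cite{BMS}, the finite symplectic quotients are the quotients of the groups $\Sp_{2g}(\Z/n)$, and the simple ones are the groups $\PSp_{2g}(p)$ with $p$ prime. We find the exact order at which this list stops being complete. Put
\[
r=\begin{cases}
\text{the least divisor of $2g-2$ greater than $2$}&\text{if } b=0,\\
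3&\text{if } b=1,\\
2&\text{if } b\ge2.
\end{cases}
\]
Thus $r$ is a prime or $4$.

\begin{mainthm}[\ref{main}]
Let $g\ge4$ and $b\ge0$, and let $\ell$ be the prime dividing $r$. The least order of a non-symplectic finite quotient of $\M(\Sigma_{g,b})$ is
\[
\ell^{2g}\,\lvert\Sp_{2g}(\Z/r)\rvert .
\]
If $r$ is odd, then there is only one such quotient of this order, and the quotient map is unique up to an automorphism of the image.
\end{mainthm}

For $b\le1$ the minimum is attained by the action on the mod $r$ homology of the unit tangent bundle, that is, by the monodromy group of $r$-spin structures. These quotients go back to Sipe \cite{Sip}; see also Trapp \cite{Tra}. For $b\ge2$ it is attained by the action on $H_1(\Sigma_{g,2};\F_2)$. One consequence of the theorem is that for $b\le1$ the second smallest simple quotient is $\PSp_{2g}(3)$.

Zimmermann also asked which finite simple groups are quotients of mapping class groups. The non-symplectic ones lie far beyond the bound above.

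\begin{mainthm}[\ref{simple}]
Let $g\ge8$ and $b\ge0$, and let $K$ be a finite quotient of $\M(\Sigma_{g,b})$.
\begin{enumerate}
\item If $K$ is simple, then $K\cong\PSp_{2g}(p)$ for a prime $p$, or $\lvert K\rvert>2^{2^{g-1}(2^g-1)-1}$.
\item If $\lvert K\rvert<2^{2^g}$, then the image of the Torelli group in $K$ is nilpotent.
\end{enumerate}
\end{mainthm}

Doubly exponential growth is the correct rate: Dunfield and Thurston \cite{DT} construct, for large $g$, alternating quotients of degree at most $60^{2g}$. Non-symplectic simple quotients also arise from quantum representations \cite{MR,DGS}.

\smallskip
As in \cite{KP}, we use the classification of finite simple groups. Alternating groups are handled by a theorem of Berrick, Gebhardt and Paris \cite{BGP}, and sporadic groups by looking at centralisers. Quotients in which the Torelli group becomes abelian are controlled by the work of Johnson. For groups of Lie type we prove the following, which does not depend on the classification.

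\begin{mainthm}[\ref{reps}]
Let $g\ge4$ and $b\ge0$. Every irreducible projective representation of $\M(\Sigma_{g,b})$ of dimension less than $2^g$, over an algebraically closed field, lifts to a linear representation that factors through $\Sp_{2g}(\Z)$.
\end{mainthm}

For $b\ge2$ there is a counterexample in dimension $2^g$ (Remark \ref{sharp}).

Representations of dimension less than $2g$ are trivial, by Franks--Handel \cite{FH} and Korkmaz \cite{Kor} over $\C$, and by \cite{KP} for projective representations over any field. For $b\le1$, complex representations were classified up to dimension $3g-3$ by Kaufmann, Salter, Zhang and Zhong \cite{KSZZ}, and up to dimension $4g-4$ by Brevidelli \cite{Bre}. Brevidelli also showed that Dehn twists act unipotently, and that the representation is not faithful, up to dimension $g(g-1)$ when $b=1$. It is asked in \cite{KSZZ} whether an irreducible representation that does not factor through $\Sp_{2g}(\Z)$ can have dimension polynomial in $g$. Theorem \ref{reps} shows that it cannot.

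To prove Theorem \ref{reps} we count how many operators $T_c-1$, for disjoint curves $c$, can be multiplied together without giving zero. This number is modelled on the degree of a polynomial functor, and the representations studied in \cite{Bre} have degree at most one. Small dimension forces small degree. Small degree leaves spare handles, and we use them as bridges, much as in virtual knot theory, to show that certain matrix coefficients depend only on algebraic intersection numbers.

We do not treat genus three, and we do not know the optimal bound in Theorem \ref{reps} when $b\le1$.

\section{Mapping class groups and their representations}

Write $\Sigma=\Sigma_{g,b}$ and $H=H_1(\Sigma_{g,0};\Z)$. The \emph{Torelli group} $\I$ is the kernel of the action of $\M(\Sigma)$ on $H$. We fix signs so that the Dehn twist $T_c$ acts on homology by $x\mapsto x+\langle c,x\rangle c$. Throughout this section $\F$ is an algebraically closed field and representations are finite-dimensional.

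A \emph{system} is a tuple of disjoint oriented simple closed curves with connected complement. Let $\Sys_j(\Sigma)$ be the set of isotopy classes of systems of $j$ curves, and write $\Sigma-\delta$ for the surface cut along $\delta$. If $S$ is a subsurface or a cut surface, $\M(S)$ acts through its natural map to $\M(\Sigma)$. The group $\M(\Sigma)$ is transitive on $\Sys_j(\Sigma)$, and the stabiliser of $\delta$ is the image of $\M(\Sigma-\delta)$.

A \emph{handle} is a one-holed torus. The $i$th of a family of disjoint handles carries curves $a_i,b_i$ meeting once. If $S$ has genus $h\ge2$, then $\M(S)$ is generated by the twists along a \emph{Lickorish family} \cite[Section 4.4]{FM}. This consists of
\begin{itemize}
\item the curves $a_i,b_i$ of $h$ disjoint handles;
\item curves $e_1,\dots,e_{h-1}$, where $e_i$ bounds a pair of pants with $a_i$ and $a_{i+1}$;
\item one further curve for each boundary component after the first, all placed at one end of the chain of handles.
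\end{itemize}
These curves are non-separating, any two meet at most once, and those other than the $e_i$ form a basis of $H_1(S;\Z)$. Looking at the other end of the chain, we see that
\begin{equation}\label{dual}
\M(S) \text{ is generated by } \M(S-c) \text{ and } T_d \text{ whenever $c$ and $d$ meet once.}
\end{equation}

We need three further known results.

\begin{thm}[{\cite[Section 2]{KP}}]\label{known}
Let $S$ have genus $h\ge2$.
\begin{enumerate}
\item The commutator subgroup of $\M(S)$ is perfect, and is the normal closure of $T_cT_d^{-1}$ for any curves $c,d$ meeting once. It is all of $\M(S)$ if $h\ge3$, and has cyclic quotient if $h=2$.
\item Every projective representation of $\M(S)$ of dimension less than $2h$ has abelian image.
\end{enumerate}
\end{thm}

\begin{thm}[Harer stability, in the range of \cite{Bol,RW}]\label{harer}
An embedding $\Sigma_{3,1}\subset\Sigma$ induces a surjection $H_2(\M(\Sigma_{3,1});\Z)\to H_2(\M(\Sigma);\Z)$.
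\end{thm}

Suppose that $b\ge1$ and that $g$ disjoint handles have been chosen. A subsurface is \emph{standard} if it contains $\partial\Sigma$ and $h$ of the handles, and its complement is a copy of $\Sigma_{g-h,1}$ containing the others. Adding a band enlarges a standard subsurface to one containing any prescribed further handle.

\begin{thm}[Putman \cite{Put}, Church--Putman {\cite[Proposition 4.5]{CP}}]\label{putman}
Let $g\ge3$ and $b\ge1$. The handles can be chosen so that $\I$ is generated by elements supported in standard subsurfaces of genus three.
\end{thm}

The references treat $b=1$. For larger $b$ one adds the kernel of the map to $\M(\Sigma_{g,1})$. By the Birman exact sequence, this kernel is generated by elements supported in standard subsurfaces of genus one.

\begin{dfn}
In a linear representation put $N_c=T_c-1$, and $N_\delta=N_{\delta_1}\cdots N_{\delta_k}$ for a system $\delta$. The \emph{degree} of a non-zero $\M(S)$-module $U$ is the largest $k$ such that $N_\delta U\ne0$ for some, equivalently every, $\delta\in\Sys_k(S)$.
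\end{dfn}

\begin{prop}\label{degree}
Let $g\ge4$ and $m=\lfloor g/2\rfloor-1$. Every projective representation $V$ of $\M(\Sigma)$ of dimension less than $2^g$ lifts to a linear representation of degree at most $m$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the central extension of $\M(\Sigma)$ by $\F^\times$ pulled back from $\GL(V)$, and let $\Gamma_S$ be its restriction to $\M(S)$. Choose disjoint subsurfaces $S_0,\dots,S_m$, each with one boundary component and of genus two, except that $S_0$ has genus three when $g$ is odd.

For two commuting subgroups of $\M(\Sigma)$, the commutators of lifts define a bimultiplicative pairing into $\F^\times$, which is trivial if either subgroup is perfect. Since $\M(\Sigma-c)$ is perfect for non-separating $c$, the groups $\Gamma_{S_i}$ commute with one another. Let $P_i=[\Gamma_{S_i},\Gamma_{S_i}]$. This group is perfect, by Theorem \ref{known}(1) and because a central extension of a cyclic group is abelian. Its augmentation ideal $I_i$ therefore satisfies $I_i^2=I_i$, and so $J=I_0\cdots I_m$ satisfies $J^2=J$. By Theorem \ref{known}(2), an irreducible $\Gamma_{S_i}$-module occurring in $V$ on which $P_i$ acts non-trivially has dimension at least twice the genus of $S_i$.

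\smallskip\noindent\textbf{Step 1: $JV=0$.}
Since $J^2=J$, it suffices to show that $J$ kills the factors of some invariant filtration. For even $g$, take a composition series for $\prod\Gamma_{S_i}$. A factor $V_0\otimes\dots\otimes V_m$ not killed by $J$ would have dimension at least $4^{m+1}=2^g$.

For odd $g$, enclose $S_0\cup S_1$ in a subsurface $R\cong\Sigma_{5,1}$ missing the other $S_i$, and use $\Gamma_R\times\Gamma_{S_2}\times\dots\times\Gamma_{S_m}$. It is enough to show that a $\Gamma_R$-composition factor $U$ with $I_0I_1U\ne0$ has dimension at least $32$. Such a $U$ has a $\Gamma_{S_0}\times\Gamma_{S_1}$-composition factor $V_0\otimes V_1$ with $\dim V_0\ge6$ and $e=\dim V_1\ge4$, on which $P_0$ and $P_1$ act non-trivially.

Take a subsurface $S'\cong\Sigma_{2,1}$ of $S_0$, put $P'=[\Gamma_{S'},\Gamma_{S'}]$, and consider the composition factors of $U$ under $\Gamma_{S'}\times\Gamma_{S_1}$. Let $\alpha$ be the total dimension of those on which $P'$ and $P_1$ are both non-trivial. Let $\beta$ be the total dimension of those on which only $P_1$ is non-trivial. A mapping class of $R$ exchanges $S'$ and $S_1$, so $\dim U\ge\alpha+2\beta$. Also $\alpha+\beta\ge6e$, whence
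\[
\dim U\ge\max\{\alpha,\,12e-\alpha\}.
\]
This is at least $32$ unless $16<\alpha<32$. In that case exactly one factor contributes to $\alpha$, and by symmetry its two tensor factors have the same dimension, so $\alpha=25$. This factor occurs in $V_0\otimes V_1$, because $P'$ is perfect and acts non-trivially on $V_0$. So $e=5$ and $\dim U\ge35$.

\smallskip\noindent\textbf{Step 2: $V$ lifts.}
Choose a handle in each $S_i$, and a lift $y_i\in P_i$ of $T_{a_i}T_{b_i}^{-1}$. By Step 1,
\begin{equation}\label{ys}
(y_0-1)\cdots(y_m-1)V=0 .
\end{equation}
So for some $l\le m$ the subspace $W=(y_0-1)\cdots(y_{l-1}-1)V$ is non-zero and fixed by $y_l$. Let $R$ now be the complement of the handles $0,\dots,l-1$, which has genus at least $g-m\ge3$. The group $\Gamma_R$ commutes with $y_0,\dots,y_{l-1}$, so it preserves $W$. By Theorem \ref{known}(1) it acts on $W$ by scalars, and this character splits the extension $\Gamma_R$. For a perfect group we have $H^2(-;\F^\times)=\Hom(H_2(-;\Z),\F^\times)$, so $\Gamma$ splits by Theorem \ref{harer}.

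\smallskip\noindent\textbf{Step 3: the degree.}
Now $V$ is linear and $y_i=T_{a_i}T_{b_i}^{-1}$. We replace the factors $y_l-1$ in \eqref{ys} by $N_{a_l}$, one at a time. The image of the product of all factors except the $l$th is fixed by $y_l$. It is also invariant under the mapping class group of the complement of the other $m$ handles. That complement has genus at least three, so its mapping class group acts trivially, and $N_{a_l}$ kills the image. In the end we obtain $N_{a_0}\cdots N_{a_m}V=0$.
\end{proof}

From now on $V$ is a linear representation of $\M(\Sigma)$. The model for the next definition is the vector $a_1\otimes\dots\otimes a_j$ in $H^{\otimes j}$.

\begin{dfn}
Fix $j\ge0$ disjoint handles and put $E_i=-N_{a_i}N_{b_i}$. A \emph{$j$-seed} is a non-zero vector $x\in V$ that is fixed by $\M(\Sigma-(a_1,\dots,a_j))$ and satisfies $E_ix=x$ for $1\le i\le j$.

A \emph{$j$-form} is an equivariant map $w\colon\Sys_j(\Sigma)\to V$ that is linear in each variable. This means that, when $j-1$ of the curves are frozen, $w$ is induced by a homomorphism on the first homology of the surface cut along them.
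\end{dfn}

The existence of a $j$-seed does not depend on the choice of handles, and a $0$-seed is a non-zero invariant vector.

\begin{lem}\label{extract}
Let $k\le g-2$, let $\delta=(a_1,\dots,a_k)$, and let $U\le V$ be invariant under the mapping class groups of the corresponding $k$ handles. If $N_\delta U$ is non-zero and fixed pointwise by $\M(\Sigma-\delta)$, then $V$ contains a $j$-seed for some $j\le k$.
\end{lem}

\begin{proof}
Fix $i$. Put $U'=\prod_{l\ne i}N_{a_l}U$, and let $A$ and $B$ be the restrictions of $N_{a_i}$ and $N_{b_i}$ to $U'$. Since $T_{a_i}$ fixes $AU'=N_\delta U$, we have $A^2=0$. Conjugating within the handle gives $B^2=0$. The braid relation now reads
\[
A+ABA=B+BAB .
\]
Multiplying by $A$ on both sides gives $ABABA=-ABA$, so $E_i$ is idempotent on $N_\delta U$. If $x=Au$ and $E_ix=0$, then $x=(A+ABA)u=(B+BAB)u$, so $Bx=0$.

The $E_i$ commute, so they have a common eigenvector $x\in N_\delta U$, with eigenvalues $0$ or $1$. Discard the handles for which $E_ix=0$. For these $T_{b_i}$ fixes $x$, so by \eqref{dual} the vector $x$ is a seed for the remaining handles.
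\end{proof}

\begin{lem}\label{linear}
Let $1\le j\le g-1$. Suppose that $V$ contains a $j$-seed $x$ but no $(j-1)$-seed. Then $w(\varphi a_1,\dots,\varphi a_j)=\varphi x$, for $\varphi\in\M(\Sigma)$, defines a $j$-form.
\end{lem}

\begin{proof}
The map $w$ is well defined and equivariant. By symmetry it is enough to freeze the last $j-1$ variables at $a_2,\dots,a_j$. We regard $w$ as a function on the oriented non-separating curves of $S=\Sigma-(a_2,\dots,a_j)$, a surface of genus at least two.

Put $y=N_{b_1}x$. The equation $E_1x=x$ says that $T_{a_1}y=y-x$, so $T_{a_1}T_{b_1}x=y$. The map $T_{a_1}T_{b_1}$ takes $a_1$ to $b_1$, oriented by the sign $\langle b_1,a_1\rangle$. Moreover its cube reverses $a_1$ and sends $x$ to $-x$. By change of coordinates, $w$ changes sign when a curve is reversed, and
\begin{equation}\label{twist}
N_d\,w(c)=\langle d,c\rangle\,w(d)
\end{equation}
for non-separating curves $c,d$ of $S$ that meet at most once.

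Take a Lickorish family for $S$. Let $\zeta$ be the sum of the values of $w$ on the three boundary curves of one of its pairs of pants, with the boundary orientation. Every curve has algebraic intersection number zero with this boundary, so by \eqref{twist} the vector $\zeta$ is fixed by $\M(S)$. All pairs of pants with connected complement are equivalent under $\M(S)$, so they all give the same $\zeta$. Choosing one that misses the handles $2,\dots,j$, we can write $\zeta=(\varphi_1+\varphi_2+\varphi_3)x$ with each $\varphi_l$ supported off these handles. Hence $E_i\zeta=\zeta$ for $i\ge2$. As there is no $(j-1)$-seed, $\zeta=0$.

It follows that some homomorphism $L\colon H_1(S;\Z)\to V$ agrees with $w$ on the whole Lickorish family. By \eqref{twist} it is equivariant, so it agrees with $w$ on every non-separating curve.
\end{proof}

Let $\beta,\delta\in\Sys_j(\Sigma)$. A \emph{reserve} for $(\beta,\delta)$ is a system $c=(c_1,\dots,c_j)$ such that, after reordering $\beta$ if necessary,
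\begin{itemize}
\item $\delta\cup c$ and $(\beta_2,\dots,\beta_j)\cup c$ are systems, and
\item $\beta_1$ is disjoint from $c_2,\dots,c_j$.
\end{itemize}
Nothing is assumed about how $\beta$ meets $\delta$. The next result holds on every surface.

\begin{prop}\label{formula}
Let $w$ be a $j$-form with $j\ge1$, and suppose that $(\beta,\delta)$ has a reserve. Then
\begin{equation}\label{perm}
N_\delta\,w(\beta)=\sum_{\sigma\in\Sym_j}\ \prod_{i=1}^j\langle\delta_{\sigma(i)},\beta_i\rangle\ w(\delta_{\sigma(1)},\dots,\delta_{\sigma(j)}).
\end{equation}
\end{prop}

\begin{proof}
Let $D(\beta)$ be the difference of the two sides. It is linear in each variable. For $j=1$ the formula follows from $T_\delta w(\beta)=w(T_\delta\beta)$ and linearity. Let $j\ge2$, and assume the result for $j-1$.

\smallskip\noindent\textbf{Step 1: a special case.}
Suppose that an entry $\gamma_i$ of $\gamma\in\Sys_j(\Sigma)$ forms a system with $\delta\smallsetminus\delta_l$, for some $l$. Suppose also that $(\gamma\smallsetminus\gamma_i,\delta\smallsetminus\delta_l)$ has a reserve in $\Sigma-\gamma_i$. We claim that $D(\gamma)=0$.

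Freezing the $i$th variable at $\gamma_i$ turns $w$ into a $(j-1)$-form on $\Sigma-\gamma_i$. By induction, $N_{\delta\smallsetminus\delta_l}w(\gamma)$ is given by \eqref{perm}. It is thus a combination of values of $w$ with $\gamma_i$ in the $i$th place and the curves of $\delta\smallsetminus\delta_l$ in the others. By linearity, $N_{\delta_l}$ multiplies each such value by $\langle\delta_l,\gamma_i\rangle$ and replaces $\gamma_i$ by $\delta_l$. This produces the terms of \eqref{perm} with $\sigma(i)=l$. The other terms vanish, since $\gamma_i$ misses $\delta\smallsetminus\delta_l$.

\smallskip\noindent\textbf{Step 2: normalising $\beta_1$.}
The first homology of $\Sigma-(\beta_2,\dots,\beta_j,c_2,\dots,c_j)$ is spanned by simple closed curves meeting $c_1$ exactly once. By linearity we may assume that $\beta_1$ is such a curve. Note that if $F\cup c_1$ is a system and $\beta_1$ misses $F$, then $F\cup\beta_1$ is a system too. Step 1 therefore gives:
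\begin{enumerate}
\item[(a)] $D$ vanishes if any one entry of $\beta$ is replaced by $c_2$; use the reserve $(c_1,c_3,\dots,c_j)$.
\item[(b)] $D$ vanishes if $\beta_1$ is replaced by $c_1$; use the reserve $(c_2,\dots,c_j)$.
\item[(c)] $D(\beta)=0$ if $\beta_1$ crosses $\delta$ at most once; use the reserve $(c_2,\dots,c_j)$.
\end{enumerate}
We now induct on the number $n$ of crossings of $\beta_1$ with $\delta$, among configurations normalised in this way. By (c) we may assume that $n\ge2$.

\smallskip\noindent\textbf{Step 3: positioning a tube.}
Cut $\Sigma$ along $c$, and collapse the two circles coming from $c_i$ to marked points $p_i,q_i$. Call the result $\Sigma'$. We think of $\Sigma$ as $\Sigma'$ with a tube joining $p_i$ to $q_i$ for each $i$. In $\Sigma'$ the curve $\beta_1$ becomes an arc $\alpha$ from $p_1$ to $q_1$.

Isotoping $\beta_i$ across $p_2$ or $q_2$, away from $\delta$, replaces it by a band sum with $c_2$. By (a) and linearity this does not change $D(\beta)$. It also preserves $n$ and all our hypotheses. Since $\Sigma'-\delta$ is connected, such moves allow us to place $p_2$ and $q_2$ anywhere off $\delta$, relative to $\beta$. Place $p_2$ beside $\alpha$, close to $p_1$. Place $q_2$ beside a point $v$ of $\alpha$ lying between its first and second crossings with $\delta$.

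\smallskip\noindent\textbf{Step 4: removing a crossing.}
Let $\beta'$ be the curve that runs from $p_2$ to $q_2$ parallel to $\alpha$ and returns through the second tube. It meets $c_2$ once, misses $c_1$, and crosses $\delta$ once. By (c), with $c_1$ and $c_2$ interchanged, $D(\beta',\beta_2,\dots,\beta_j)=0$.

Let $\beta''$ be the curve that runs along a short arc from $p_1$ to $p_2$, through the second tube to $q_2$, along $\alpha$ from $v$ to $q_1$, and back through the first tube. It crosses $\delta$ exactly $n-1$ times and meets $c_1$ once. It misses the curve $c_2'$ that encircles $p_1$, $p_2$ and the short arc. Since $c_2'$ is homologous to $\pm c_1\pm c_2$, the tuple $(c_1,c_2',c_3,\dots,c_j)$ is a reserve for $((\beta'',\beta_2,\dots,\beta_j),\delta)$. By induction on $n$, we have $D(\beta'',\beta_2,\dots,\beta_j)=0$.

Finally, in the homology of $\Sigma-(\beta_2,\dots,\beta_j)$ the class $\beta_1-\beta'-\beta''$ is a combination of $c_1$ and $c_2$. By (a), (b) and linearity, $D(\beta)=0$.
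\end{proof}

\begin{thm}\label{reps}
Let $g\ge4$ and $b\ge0$. Every irreducible projective representation of $\M(\Sigma_{g,b})$ of dimension less than $2^g$, over an algebraically closed field, lifts to a linear representation that factors through $\Sp_{2g}(\Z)$.
\end{thm}

\begin{proof}
By Proposition \ref{degree}, the representation lifts to a linear representation $V$ of degree $k\le g/2-1$. Pulling back to $\Sigma_{g,1}$ if $b=0$, we may assume that $b\ge1$. Use the handles of Theorem \ref{putman}.

For $\delta\in\Sys_k(\Sigma)$, the space $N_\delta V$ is fixed by the twist along every non-separating curve of $\Sigma-\delta$, hence by $\M(\Sigma-\delta)$. By Lemma \ref{extract} there is a $j$-seed $x$ with $j\le k$, and we take $j$ minimal. Thus $g\ge2j+2$. We will show that $\I$ fixes $x$. This suffices, since $\I$ is normal and $V$ is irreducible.

We may assume that $j\ge1$. Put $\beta=(a_1,\dots,a_j)$, and let $w$ be the $j$-form of Lemma \ref{linear}, so that $x=w(\beta)$. Let $t\in\I$ be supported in a standard subsurface $X$ of genus three, and suppose for a contradiction that $u=(t-1)x\ne0$. Let $s$ be the number of the first $j$ handles that lie in $X$. Then $s\ge1$, as otherwise $t$ would fix $\beta$.

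Put $h_0=j+3-s$. After renumbering the later handles, choose standard subsurfaces
\[
X\subset X_{h_0}\subset X_{h_0+1}\subset\dots\subset X_{j+3},
\]
where $X_h$ contains the first $h$ handles. Let $Y_h=X_{h+1}-a_{h+1}$, so that $X_h\subset Y_h\subset X_{h+1}$. For $Z$ one of these surfaces, let $d(Z)$ be the degree of the $\M(Z)$-module generated by $u$. Then $d(X_h)\le d(Y_h)\le d(X_{h+1})$. We claim that
\begin{equation}\label{ends}
d(X_{h_0})\ge h_0-3\qquad\text{and}\qquad d(Y_{j+2})\le j-1 .
\end{equation}

For the first inequality, $t$ commutes with $E_i$ for the $j-s=h_0-3$ indices $i\le j$ whose handle misses $X$. So $u$ is fixed by the product of these $E_i$, and hence lies in the image, on the module it generates, of the product of the corresponding $N_{a_i}$.

For the second, let $\varphi\in\M(Y_{j+2})$ and $\delta\in\Sys_j(Y_{j+2})$. The system $(a_{j+3},\dots,a_{2j+2})$ is a reserve for both $(\varphi t\beta,\delta)$ and $(\varphi\beta,\delta)$. Since $t$ acts trivially on $H$, Proposition \ref{formula} gives
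\[
N_\delta\varphi u=N_\delta w(\varphi t\beta)-N_\delta w(\varphi\beta)=0 .
\]

Let $h\ge h_0$ be minimal with $d(Y_h)\le h-3$. By \eqref{ends} we have $h\le j+2$. By \eqref{ends} and minimality, $d(X_h)=d(Y_h)=h-3$. Let $U$ be the $\M(X_h)$-module generated by $u$, and put $\delta=(a_1,\dots,a_{h-3})$, so that $N_\delta U\ne0$.

The group $\M(\Sigma-X_h)$ fixes $x$ and commutes with $\M(X_h)$, so it fixes $N_\delta U$. So does the twist along any non-separating curve of $Y_h-\delta$, because $d(Y_h)=h-3$. These elements generate $\M(\Sigma-\delta)$. Indeed, take a Lickorish family for $\Sigma-\delta$ that starts in $X_h-\delta$, with the extra curves at that end. Its curve joining handle $h$ to handle $h+1$ lies in $Y_h-\delta$, and every other curve lies in $X_h-\delta$ or in $\Sigma-X_h$.

Lemma \ref{extract} now gives a $j'$-seed with $j'\le h-3<j$, which contradicts the minimality of $j$. So $tx=x$, and Theorem \ref{putman} completes the proof.
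\end{proof}

\begin{rmk}\label{sharp}
Let $b\ge2$, and let $\alpha$ be an arc joining two boundary components. Recording the class of $\varphi(\alpha)-\alpha$, together with the action of $\varphi$ on $H$, gives a homomorphism
\begin{equation}\label{arc}
\M(\Sigma)\to(H/2H)\rtimes\Sp_{2g}(\Z).
\end{equation}
Pushing one of the two boundary components around loops shows that $\I$ maps onto $H/2H$.

The complex algebra with generators $U_x$, for $x\in H$, and relations $U_xU_y=i^{\langle x,y\rangle}U_{x+y}$ and $U_{2x}=1$ is the algebra of $2^g\times2^g$ matrices. The group $\Sp_{2g}(\Z)$ acts on it by permuting the generators, and $H/2H$ acts by conjugation by the $U_x$. This is the Weil representation $(H/2H)\rtimes\Sp_{2g}(\Z)\to\PGL_{2^g}(\C)$. Composing with \eqref{arc} gives a projective representation of dimension $2^g$ whose restriction to $\I$ is irreducible. So the bound in Theorem \ref{reps} is optimal.
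\end{rmk}

\section{Minimal non-symplectic quotients}

In this section $g\ge4$ and $\mu=2^{g-1}(2^g-1)$. We use the following two theorems for all surfaces of genus at least three: every non-trivial quotient of $\M(\Sigma_{g,b})$ has order at least $\lvert\Sp_{2g}(2)\rvert$ \cite{KP}, and every proper subgroup has index at least $\mu$ \cite{BGP}.

\subsection{The spin quotients}\label{spin}

For $n$ equal to $4$ or a prime, with prime divisor $\ell$, put $f_n=\ell^{2g}\lvert\Sp_{2g}(\Z/n)\rvert$. Let $f=f_r$, with $r$ as in the introduction. The order of $\Sp_{2g}(\Z/n)$ lies between $\frac12n^{2g^2+g}$ and $n^{2g^2+g}$. It follows that $f_n$ increases with $n$. Since $r\le g$, we also get
\begin{equation}\label{sizes}
f<g^{2g^2+3g}<2^{\mu-1},\qquad \log_2f<70,\ 120,\ 209,\ 189\quad\text{for } g=4,\ 5,\ 6,\ 7 .
\end{equation}

For $b\ge2$, reducing \eqref{arc} modulo $2$ gives a non-symplectic quotient of order $f_2$.

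For $b=1$, let $\widetilde H$ be the first homology of the unit tangent bundle of $\Sigma$. It is an extension of $H$ by the class $z$ of the fibre. We recall the following from \cite{J1,J2,Tra}.
\begin{itemize}
\item The Johnson homomorphism $\tau\colon\I\to\Lambda^3H$, followed by the contraction $\Lambda^3H\to H$, is an equivariant epimorphism $\kappa\colon\I\to H$. It sends a genus one bounding pair map to the class of its curves, suitably oriented.
\item An element $t\in\I$ acts on $\widetilde H$ by $y\mapsto y\pm2\langle\kappa(t),y\rangle z$, with a sign independent of $t$.
\item The action on $\widetilde H/2$ factors through $\Sp_{2g}(2)$. The tangent lifts of simple closed curves give an equivariant lift $u\mapsto\tilde u\in\widetilde H/2$ of the non-zero elements of $H/2$, and for $u\ne v$ we have
\begin{equation}\label{lift}
\widetilde{u+v}=\tilde u+\tilde v+(1+\langle u,v\rangle)z .
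\end{equation}
\end{itemize}

For $n$ equal to $4$ or an odd prime, let $Q_n$ be the image of $\M(\Sigma_{g,1})$ in $\Aut(\widetilde H/n)$. The kernel of $Q_n\to\Sp_{2g}(\Z/n)$ consists of maps $y\mapsto y+\langle x,y\rangle z$ with $x\in H/n$. Every $x\in2H/nH$ arises from $\I$. When $n=4$ no other $x$ occurs, since the kernel acts trivially on $\widetilde H/2$. So $Q_n$ is a non-symplectic quotient of order $f_n$. If $n$ divides $2g-2$, then $\widetilde H/n$ is also the mod $n$ homology of the unit tangent bundle of the closed surface, so $Q_n$ is a quotient of $\M(\Sigma_{g,0})$.

Thus, for every $b$, there is a non-symplectic quotient of order $f$.

\subsection{Alternating groups and groups of Lie type}

\begin{prop}\label{lie}
Let $K$ be a non-symplectic finite simple quotient of $\M(\Sigma)$.
\begin{enumerate}
\item If $K$ is alternating or classical, then $\lvert K\rvert>2^{\mu-1}$.
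\item If $K$ is exceptional of Lie type, then $g\le7$, and either $\lvert K\rvert>f$ or $K\cong\mathtt F_4(2)$.
\end{enumerate}
\end{prop}

\begin{proof}
An alternating quotient has degree at least $\mu$, so its order exceeds $2^{\mu-1}$.

By Theorem \ref{reps}, every non-trivial projective representation of $K$ has dimension at least $2^g$. A simple classical group whose natural module has dimension $n\ge16$ has order greater than $2^{n(n-1)/2-1}$; the smallest are the groups $\Omega_n^\pm(2)$. Taking $n\ge2^g$ proves (1).

The types ${}^2\mathtt B_2$, $\mathtt G_2$, ${}^2\mathtt G_2$ and ${}^3\mathtt D_4$ have projective representations of dimension at most $8$, so they do not occur. The types $\mathtt F_4$, ${}^2\mathtt F_4$, $\mathtt E_6$ and ${}^2\mathtt E_6$ have representations of dimension at most $27$, which forces $g=4$. Their orders exceed $2^{70}$, except for $\mathtt F_4(2)$ and the Tits group, and the latter is smaller than $\Sp_8(2)$. Type $\mathtt E_7$ has a representation of dimension $56$ and order greater than $2^{132}$, so $g\le5$. Type $\mathtt E_8$ has a representation of dimension $248$ and order greater than $2^{247}$, so $g\le7$. Now (2) follows from \eqref{sizes}.
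\end{proof}

\subsection{Sporadic groups}

Call a finite group \emph{thin} if, modulo a soluble normal subgroup, it embeds in a product of groups of the form $\PGL_3(\F)$. By Theorem \ref{known}, every homomorphism from $\M(\Sigma_{2,1})$ to a thin group has abelian image.

The following facts can be read from \cite{Atlas} and \cite[Table 5.3]{GLS}. Let $K$ be a sporadic group or $\mathtt F_4(2)$, let $\xi\in K$ have order $5$, and put $C=C_K(\xi)$.
\begin{enumerate}
\item[(S1)] Every composition factor of $C$ is smaller than $\Sp_6(2)$, except for $\mathrm{HS}$ when $K=\mathrm B$ and $\mathrm{HN}$ when $K=\mathrm M$.
\item[(S2)] If $\lvert K\rvert<2^{70}$, then $C$ is thin, except that $C/\langle\xi\rangle$ is $\Sym_6$ when $K=\mathtt F_4(2)$, is $\Sym_7$ when $K=\mathrm{Fi}_{23}$, and can be $\mathrm J_2$ or $(\Alt_5\times\Alt_5).2$ when $K=\mathrm{Co}_1$.
\item[(S3)] The proper subgroups of $\mathrm{HS}$ are smaller than $\Sp_6(2)$, those of $\mathrm{HN}$ are smaller than $\Sp_8(2)$, and those of $\mathrm J_2$ are thin.
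\item[(S4)] An element of order $11$ in $\mathrm B$ has centraliser $11\times\Sym_5$. An element of order $19$ in $\mathrm M$ has centraliser $19\times\Alt_5$. An element of order $7$ in $\mathrm{Co}_1$ has a centraliser of order at most $17640$.
\end{enumerate}

\begin{prop}\label{sporadic}
If a sporadic group or $\mathtt F_4(2)$ is a quotient $K$ of $\M(\Sigma)$, then $g\le5$ and $\lvert K\rvert>f$.
\end{prop}

\begin{proof}
Take disjoint subsurfaces $S\cong\Sigma_{2,1}$ and $S'\cong\Sigma_{g-2,1}$, and let $G$ and $G'$ be the images of their mapping class groups in $K$. These commute with each other, and are non-abelian by Theorem \ref{known}(1).

Let $T_1,\dots,T_4$ be the twists along a chain in $S$, and put $\theta=T_1T_2T_3T_4$. Then $\theta^{10}$ is central in $\M(S)$, and $\theta^2$ conjugates $T_1$ to $T_3$. If $5$ did not divide $\lvert G\rvert$, the image of $\theta^2$ would be central in $G$, so $T_1$ and $T_3$ would have the same image. The images of $T_3$ and $T_4$ would then commute, and so be equal by the braid relation, making $G$ abelian. Hence $G$ contains an element $\xi$ of order $5$, and $G'\le C=C_K(\xi)$.

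\smallskip\noindent\textbf{Suppose that $g\ge5$.}
Then $G'$ has a simple quotient of order at least $\lvert\Sp_{2g-4}(2)\rvert$. By (S1), $K$ is $\mathrm B$ or $\mathrm M$. If $K=\mathrm B$, that quotient is $\mathrm{HS}$ by (S3), so $G$ centralises an element of order $11$. If $K=\mathrm M$ and $g\ge6$, it is $\mathrm{HN}$, so $G$ centralises an element of order $19$. In both cases $G$ lies in a thin group by (S4), which is impossible. This leaves $K=\mathrm M$ and $g=5$, where $\lvert K\rvert>2^{120}>f$.

\smallskip\noindent\textbf{Suppose that $g=4$ and $\lvert K\rvert\le f$.}
The group $C$ is not thin, so $X=C/\langle\xi\rangle$ is one of the four groups in (S2). The three possible groups $K$ are larger than $f_2$, so $b\le1$. The image of $G'$ in $X$ is not soluble, and lies in no thin subgroup.

If $X=\mathrm J_2$, then $G'$ maps onto $X$ by (S3), so it contains an element of order $7$. The centraliser of this element contains $G$, which is conjugate to $G'$ and hence has order at least $\lvert\mathrm J_2\rvert=604800$. This contradicts (S4).

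In the other cases let $t_1,\dots,t_5\in X$ be the images of the twists along a chain that generates $\M(S')$. They are conjugate, and consecutive ones do not commute. The subgroup $\langle t_3,t_4\rangle$ is non-abelian with cyclic abelianisation, so $C_X(t_1)$ is not nilpotent. We claim that $t_1^2=1$.

If $X=(\Alt_5\times\Alt_5).2$, then $t_1$ must exchange the two factors, since the subgroup normalising both is thin. An element that exchanges them and has non-trivial square has abelian centraliser, so the claim holds.

If $X\le\Sym_7$ and $t_1^2\ne1$, then $t_1$ has cycle type $3$, $4$ or $3^2$, as the other types have nilpotent centralisers. For the types $4$ and $3^2$, any two conjugates of $t_1$ in its centraliser commute, contrary to the existence of $t_3$ and $t_4$. For type $3$, the centraliser of $\langle t_1,t_2\rangle$ moves at most three points, so $t_4$ and $t_5$ commute. This proves the claim.

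Hence the square of the first twist has central image in $G'$. By \eqref{dual} its image is central in $K$, and so trivial. For $b\le1$, the squares of non-separating twists generate the kernel of $\M(\Sigma)\to\Sp_{2g}(2)$, by Humphries \cite{Hum}. So $K\cong\Sp_8(2)$, a contradiction.
\end{proof}

\begin{thm}\label{simple}
Let $g\ge8$ and $b\ge0$, and let $K$ be a finite quotient of $\M(\Sigma_{g,b})$.
\begin{enumerate}
\item If $K$ is simple, then $K\cong\PSp_{2g}(p)$ for a prime $p$, or $\lvert K\rvert>2^{\mu-1}$.
\item If $\lvert K\rvert<2^{2^g}$, then the image of $\I$ in $K$ is nilpotent.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) follows from Propositions \ref{lie} and \ref{sporadic} and the classification of finite simple groups.

For (2) it suffices to show that $\I$ centralises every chief factor of $K$. An abelian chief factor is an irreducible module of dimension less than $2^g$ over some $\F_p$. By Theorem \ref{reps}, the group $\I$ acts on it unipotently, and therefore, being normal, trivially.

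A non-abelian chief factor is a product of fewer than $\mu$ copies of a simple group $S$. These are permuted transitively, so there is only one. Since $K$ is perfect and the outer automorphism group of $S$ is soluble, the image of $K$ in $\Aut(S)$ is $S$. By Propositions \ref{lie} and \ref{sporadic} this quotient is symplectic.
\end{proof}

\subsection{Abelian images of the Torelli group}

We recall Johnson's description of the abelianisation of $\I$ for $b=1$ \cite{J3}. The group $\I$ is generated by the genus one bounding pair maps. For odd $p$, the map $\tau$ induces an isomorphism $H_1(\I;\F_p)\cong\Lambda^3(H/p)$.

For $p=2$, let $B_i$ be the space of polynomial functions of degree at most $i$ on the set of quadratic refinements $q$ of the intersection form. Then $B_i/B_{i-1}\cong\Lambda^i(H/2)$ and $H_1(\I;\F_2)\cong B_3$, and the projection to $B_3/B_2$ is induced by $\tau$. Write $\bar v$ for the function $q\mapsto q(v)+1$, so that
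\begin{equation}\label{bar}
\overline{u+v}=\bar u+\bar v+\langle u,v\rangle+1 .
\end{equation}
A bounding pair map of class $c$ that encloses the first handle is sent to $q(a_1)q(b_1)\,\bar c$.

\begin{lem}\label{modules}
Let $N$ be an irreducible $\F_p[\Sp_{2g}(\Z)]$-module, and let $\I\to N$ be an equivariant epimorphism. Then $N$ is not the trivial module. If $b=1$ and $\dim N<8\binom g3$, then $N\cong H/p$ and the epimorphism is $\kappa$ modulo $p$.
\end{lem}

\begin{proof}
Let $b=1$. The genus one bounding pair maps are conjugate to one another and to their inverses. So the coinvariants of $H_1(\I;\Z)$ are generated by their common class $y$, and $2y=0$. By \eqref{bar}, the functions $\bar c$ for the three non-zero classes $c$ in the second handle sum to zero. Hence $3y=0$, and the coinvariants vanish. For any $b$, the five-term exact sequence identifies the coinvariants with the cokernel of $H_2(\M(\Sigma);\Z)\to H_2(\Sp_{2g}(\Z);\Z)$. So they vanish for all $b$, and $N$ is non-trivial.

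Now let $b=1$ and $\dim N<8\binom g3$. Fix three handles, and let $u,v,w$ range over the non-zero classes in the respective handles. The elements $u\wedge v\wedge w$, or $\bar u\bar v\bar w$ if $p=2$, span an irreducible $8$-dimensional submodule of $H_1(\I;\F_p)$ for $\SL_2(\Z)^g$. These $\binom g3$ submodules are pairwise non-isomorphic, and are permuted transitively by elements of $\Sp_{2g}(\Z)$. Therefore they all die in $N$.

Suppose that $p=2$. Then $\bar u\bar v\bar w$ dies for every independent isotropic triple $u,v,w$. By \eqref{bar},
\[
\bar a_1\bar a_2=\bar a_1\bar a_2\,(\overline{a_3+a_4}+\bar a_3+\bar a_4),
\]
so $\bar a_1\bar a_2$ dies. In the same way $\bar a_1$ and $1$ die. The isotropic products $u\wedge v$ span a hyperplane of $\Lambda^2(H/2)$, so the image of $B_2$ in $N$ is a submodule of dimension at most one. As $N$ is irreducible and non-trivial, this image is zero.

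For every $p$, then, $N$ is a quotient of $\Lambda^3(H/p)$ in which $a_1\wedge a_2\wedge a_3$ dies. The orbit of this element spans the kernel of the contraction onto $H/p$. Indeed, that kernel is spanned by the isotropic basis monomials and the elements $x\wedge(a_i\wedge b_i-a_l\wedge b_l)$, with $x$ in a third handle, and the latter are obtained by expanding $x\wedge(a_i+a_l)\wedge(b_i-b_l)$. Since $H/p$ is irreducible, the lemma follows.
\end{proof}

\begin{lem}\label{two}
Let $b=1$. Let $K$ be a finite quotient of $\M(\Sigma)$ in which $\I$ maps onto $N\cong H/2$ by $\kappa$ modulo $2$. Then $\lvert K\rvert\ge f_4$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the kernel of $\Sp_{2g}(\Z)\to K/N$. It acts trivially on $N$, so its elements are congruent to $1$ modulo $2$. Each $\lambda\in\Lambda$ lifts to a mapping class that dies in $K$. This lift is unique up to an element of $\I$ on which $\kappa$ is even, and such elements act trivially on $\widetilde H/4$. The lift therefore acts on $\widetilde H/4$ as $1+2L(\lambda)$, where
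\[
L\colon\Lambda\to\Hom(H/2,\widetilde H/2)=(H/2)\otimes(\widetilde H/2)
\]
is an equivariant homomorphism lifting $\lambda\mapsto(\lambda-1)/2$. Here $u\otimes y$ stands for the map $x\mapsto\langle u,x\rangle y$.

If $-1\in\Lambda$, then $L(-1)$ is an equivariant linear section $H/2\to\widetilde H/2$. It must have the form $u\mapsto\tilde u+\epsilon z$ with $\epsilon$ constant, which contradicts \eqref{lift}. So $-1\notin\Lambda$. We will show that every element of $\Lambda$ is congruent to $\pm1$ modulo $4$. Then $\Lambda$ is a proper subgroup of the group of all such matrices, so its index is at least $\lvert\Sp_{2g}(\Z/4)\rvert$, as required.

Write $T_u$ for the transvection along $u\in H$. For orthogonal $u,v$, let $E(u,v)$ be the map $x\mapsto x+\langle u,x\rangle v+\langle v,x\rangle u$. Then
\begin{equation}\label{eichler}
E(u,v)E(u,v')=E(u,v+v')\,T_u^{\langle v,v'\rangle},\qquad E(u,u)=T_u^2 .
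\end{equation}
Call $(u,v)$ \emph{good} if it is a basis of an isotropic direct summand of $H$. All good pairs are equivalent under $\Sp_{2g}(\Z)$.

Suppose that some $\lambda\in\Lambda$ is not scalar modulo $4$. We first show that $\Lambda$ contains $E(u,v)^{2n}$ for some odd $n$ and all good pairs. There is a primitive $c$ with $\lambda c=c+2d$, where $c$ and $d$ are independent modulo $2$. Put $\gamma=T_{\lambda c}T_c^{-1}\in\Lambda$. Choose a primitive $u$ orthogonal to $c$ and $d$, and not in their span modulo $2$. Choose $v$ orthogonal to $u$ with $\langle c,v\rangle$ odd. Then $\gamma u=u$ and $\gamma v=v+2y$, with $y\equiv d$ or $c+d$ modulo $2$. So $\Lambda$ contains $[\gamma,E(u,v)]$, which is $E(u,2y)$ times a power of $T_u$. Choose $e$ such that $(u,e)$ is good and $n=\langle e,y\rangle$ is odd. Taking the commutator with $T_e$ shows that $\Lambda$ contains
\[
E(u,2ne)\,T_u^{\pm4n^2}=E(u,e\pm nu)^{2n},
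\]
and the pair $(u,e\pm nu)$ is good.

Put $\lambda_{u,v}=E(u,v)^{2n}$ for good pairs. Then $L(\lambda_{u,v})=u\otimes\tilde v+v\otimes\tilde u+\eta\otimes z$ for some $\eta\in H/2$. The vector $\eta$ is fixed by the stabiliser of $(u,v)$, so it lies in the span of $u$ and $v$. It is also symmetric in $u$ and $v$. Hence $\eta=\epsilon(u+v)$ for a constant $\epsilon\in\F_2$.

By \eqref{eichler} we have $\lambda_{u,u+v}=\lambda_{u,v}T_u^{4n}$, and so \eqref{lift} gives $L(T_u^{4n})=(1+\epsilon)\,u\otimes z$. Applying $L$ to the relation $\lambda_{u,v}\lambda_{u,v'}=\lambda_{u,v+v'}T_u^{4n^2\langle v,v'\rangle}$ now yields
\[
1+\langle v,v'\rangle+\epsilon=\langle v,v'\rangle(1+\epsilon)\quad\text{in }\F_2 .
\]
For $(u,v,v')=(a_1,a_2,a_3)$ this gives $\epsilon=1$. For $(u,v,v')=(a_1,a_2,b_2)$ it gives $\epsilon=1+\epsilon$, a contradiction.
\end{proof}

\begin{thm}\label{main}
Let $g\ge4$ and $b\ge0$, and let $\ell$ be the prime dividing $r$. The least order of a non-symplectic finite quotient of $\M(\Sigma_{g,b})$ is $\ell^{2g}\lvert\Sp_{2g}(\Z/r)\rvert$. If $r$ is odd, then $Q_r$ is the only such quotient of this order, and the quotient map is unique up to an automorphism of $Q_r$.
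\end{thm}

\begin{proof}
Let $K$ be a non-symplectic quotient of least order, so that $\lvert K\rvert\le f$ by Section \ref{spin}. Every proper quotient of $K$ is symplectic. Hence the image $N$ of $\I$ is the unique minimal normal subgroup of $K$.

Suppose that $N$ is non-abelian. By \eqref{sizes} it has fewer than $\mu$ simple factors, so it is simple. Then $K$ embeds in $\Aut(N)$, and $K=N$ because $K$ is perfect. This contradicts Propositions \ref{lie} and \ref{sporadic}.

So $N$ is an irreducible $\F_p[\Sp_{2g}(\Z)]$-module for some prime $p$. It is non-trivial by Lemma \ref{modules}, and so has dimension at least $2g$ by Theorem \ref{known}. Also $K/N$ is non-trivial, so
\begin{equation}\label{count}
\lvert K\rvert\ge p^{\dim N}\lvert\Sp_{2g}(2)\rvert>p^{\dim N}\,2^{2g^2+g-1}.
\end{equation}
In particular $\lvert K\rvert\ge f_2$, which settles the case $b\ge2$.

Let $b\le1$, and regard $K$ as a quotient of $\M(\Sigma_{g,1})$. If $\dim N\ge8\binom g3$, then \eqref{count} and \eqref{sizes} give $\lvert K\rvert>f$, unless $g=4$ and $p=2$. In that case $N$ is a quotient of $B_3$, and so is an irreducible $2$-modular representation of $\Sp_8(2)$ of dimension at least $32$. The smallest such representation has dimension $48$ \cite{Lub}, and again $\lvert K\rvert>f$.

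By Lemma \ref{modules}, therefore, $N\cong H/p$ and $\I$ maps to $N$ by $\kappa$. If $p$ is odd, then $K/N$ maps onto $\Sp_{2g}(p)$ through its action on $N$, so $\lvert K\rvert\ge f_p$. If $p=2$, then $\lvert K\rvert\ge f_4$ by Lemma \ref{two}. For $b=1$ it follows that $\lvert K\rvert\ge f_3=f$.

For $b=0$, the kernel of $\M(\Sigma_{g,1})\to\M(\Sigma_{g,0})$ contains a bounding pair map of genus $g-1$. The value of $\kappa$ on it is $g-1$ times a primitive class, so $p$ divides $g-1$. Thus $r\le p$ if $p$ is odd, and $r\le4$ if $p=2$. In both cases $\lvert K\rvert\ge f$.

Finally, let $r$ be odd. Since $\lvert K\rvert=f_r$, we must have $p=r$ and $K/N=\Sp_{2g}(r)$. The maps to $K$ and to $Q_r$ then restrict to equivariant homomorphisms from the level $r$ subgroup of $\M(\Sigma)$ to $H/r$, and after rescaling these agree on $\I$. Their difference is an equivariant homomorphism from the level $r$ subgroup of $\Sp_{2g}(\Z)$ to $H/r$. It vanishes, because $-1$ centralises the source and negates the target. So the maps to $K$ and to $Q_r$ have the same kernel.
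\end{proof}

\end{document}
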